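\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\opn}[1]{\lVert#1\rVert_{\mathrm{op}}}
\newcommand{\cont}[1]{\stackrel{#1}{\frown}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\Fo}{\mathcal{F}}
\newcommand{\An}{\mathcal{O}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fourth Moment rigidity on Wigner space}
\author{Claude}
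\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a vector of Wigner integrals whose fourth moment is close enough to the semicircular value is carried, by an automorphism of the Wigner space, to an invertible function of integrals of order one. In particular, it generates a freely complemented copy of the semicircular algebra. For all mirror-symmetric kernels, the function differs from the identity in operator norm by at most a constant times the square root of the fourth moment gap. For integrals of equal order we find the exact rate. The proof combines a contraction formula for trace-preserving derivations with a Newton iteration. As an application, we show that balls in a finite Wigner chaos are norm compact up to automorphisms, which identifies all limit laws in such a chaos.
\end{abstract}
\maketitle

\section{Introduction}

Let $(\A,\varphi)$ be the tracial $W^*$-probability space generated by a free Brownian motion. Let $F=(F_1,\dots,F_d)$ be a vector of self-adjoint Wigner integrals of orders between $1$ and $n$ with $\varphi(F_iF_j)=\delta_{ij}$, and let $s=(s_1,\dots,s_d)$ be a standard semicircular system consisting of integrals of order one. The \emph{fourth moment gap}
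\begin{equation}\label{gap}
\Delta=\Delta(F)=\varphi\big((F_1^2+\dots+F_d^2)^2\big)-d(d+1)
\end{equation}
is non-negative, and equals $\varphi(F^4)-2$ when $d=1$. By the Fourth Moment Theorem of Kemp, Nourdin, Peccati and Speicher \cite{KNPS} and its vector form \cite{NPS}, $F$ converges in law to $s$ when $\Delta\to0$.

For $d=1$, a bound of order $\Delta^{1/2}$ on a smooth distance between the two laws was obtained in \cite{KNPS} for integrals of order two. Bourguin and Campese \cite{BC} extended it to fully symmetric kernels of any order. Self-adjointness only requires mirror symmetry, and an example of Speicher \cite[Remark 3.9]{BC} shows that their gradient estimate fails in that generality. C\'ebron \cite{Ceb} reached all kernels with a smaller exponent, proving $W_2(F,s)\le n^{3/4}\Delta^{1/4}$. Wasserstein bounds have since been given for vectors by Diez \cite{Diez} and for sums of two integrals by Chen and Li \cite{CL}.

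These results measure a distance between laws. They do not identify the algebra generated by $F$, or its position inside $\A$. In this paper we show that the fourth moment determines both exactly, before any limit is taken. Our main result reads as follows (see Theorem \ref{main} for the full statement).

\begin{theorem*}
There are constants $c,C>0$, depending only on $n$ and $d$, such that if $\Delta\le c$, then some trace-preserving automorphism $\alpha$ of $\A$ satisfies
\begin{equation*}
\alpha\big(C^*(F_1,\dots,F_d)\big)=C^*(s_1,\dots,s_d)
\quad\text{and}\quad
\max_i\opn{\alpha(F_i)-s_i}\le C\sqrt{\Delta}.
\end{equation*}
In particular, $W^*(F)\cong L(\mathbb F_d)$ and $\A=W^*(F)*\mathscr Q$ with $\mathscr Q\cong L(\mathbb F_\infty)$.
\end{theorem*}

In other words, $\A$ is also generated by a second free Brownian motion whose first $d$ unit increments generate the same algebra as $F$ and lie within $C\sqrt\Delta$ of $F$. No symmetry beyond self-adjointness is assumed, and the exponent $1/2$ is optimal. For integrals of equal order, the distance has exact order $\max|\varphi(F_iF_jF_l)|+\Delta$. This is a free multivariate form, in operator norm, of the optimal Fourth Moment Theorem of Nourdin and Peccati \cite{NP15}. We also deduce that the free Fisher information and the non-microstates free entropy of $F$ are within $C\Delta$ of those of $s$.

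The method applies to non-central limits as well. Write $\mathcal P_n$ for the sum of the Wigner chaoses of orders at most $n$. The following is proved in Section \ref{compact}.

\begin{theorem*}
Every bounded sequence of self-adjoint $d$-tuples in $\mathcal P_n$ has a subsequence which, after a suitable automorphism is applied to each term, converges in operator norm to a tuple in $\mathcal P_n$.
\end{theorem*}

Hence the joint laws of tuples in $\mathcal P_n$ form a closed set, on which convergence in law implies convergence in the free Wasserstein distance $W_\infty$. For Gaussian polynomials, closedness in law is a theorem of Herry, Malicet and Poly \cite{HMP}.

The proof of the main result has two parts. We first build a flow of automorphisms which approximately rotates $F$ onto fresh semicircular variables. The remaining error is then removed by a Newton iteration in the style of Moser \cite{Mos}, which alternates automorphisms of $\A$ with changes of generators in the algebra of $F$. Since $F$ may involve infinitely many semicircular variables, all estimates must be made in $L^2$-norms of kernels. In these norms, ordinary differentiation and substitution are unbounded, because they produce traces of kernels. The traces cancel for trace-preserving derivations (Lemma \ref{derivation}), and we remove them from substitutions by using the free Appell polynomials of Anshelevich \cite{Ans} (Lemma \ref{substitution}).

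The first exact result of this kind near the semicircular law was the superconvergence theorem of Bercovici and Voiculescu \cite{BV95} for sums of free variables. The closest work in several variables is the free transport of Guionnet and Shlyakhtenko \cite{GS} and its triangular version due to Jekel \cite{Jek}, which gives free complementation for certain perturbations of generators. Those results start from a free Gibbs law with a nearly quadratic or convex potential, and no such potential is given here. Which subalgebras of free group factors are freely complemented is a question emphasized by Popa; see \cite{BDH}. Trace-preserving vector fields of a semicircular system were described and exponentiated by Voiculescu \cite{Voi02}. Limits of automorphisms have recently been used for free complementation by Shlyakhtenko \cite{Shl1,Shl2}, and trace-preserving flows for the isomorphism of the free group factors in \cite{OAI}. We do not use the results of these three preprints.

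Section \ref{prelim} fixes notation. Section \ref{results} develops the flows and the diagram estimates and then proves the main theorem. Section \ref{compact} treats general limit laws.

\section{Preliminaries}\label{prelim}

\subsection{Wigner integrals and the fourth moment}
We refer to \cite{NS} for free probability and free cumulants. Put $H=L^2(\R_+)$, so that $H^{\otimes k}=L^2(\R_+^k)$, and $\Fo=\bigoplus_{k\ge0}H^{\otimes k}$. Hilbert space norms are written $\norm{\cdot}$ and operator norms $\opn{\cdot}$. For $f\in H^{\otimes k}$ and $g\in H^{\otimes l}$, the adjoint and the nested contractions are
\begin{align*}
f^*(t_1,\dots,t_k)&=\overline{f(t_k,\dots,t_1)},\\
f\cont{p}g(\mathbf t,\mathbf t')&=\int f(\mathbf t,u_1,\dots,u_p)\,g(u_p,\dots,u_1,\mathbf t')\,du_1\cdots du_p .
\end{align*}
A kernel is mirror-symmetric if $f=f^*$. By \cite[Section 5.3]{BS}, the Wigner integrals $I_k$ define a unitary map from $\Fo$ onto $L^2(\A,\varphi)$, with $I_k(f)^*=I_k(f^*)$ and
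\begin{equation}\label{product}
I_k(f)I_l(g)=\sum_{p=0}^{k\wedge l}I_{k+l-2p}(f\cont{p}g),\qquad \opn{I_k(f)}\le(k+1)\norm f .
\end{equation}
We identify $x=\sum_kI_k(x^{(k)})$ with its sequence of kernels $(x^{(k)})\in\Fo$.

Fix a real orthonormal basis $(e_j)_{j\ge1}$ of $H$. Put $s_j=I_1(e_j)$, $s=(s_1,\dots,s_d)$ and $E=\operatorname{span}(e_1,\dots,e_d)$. For a word $w=i_1\cdots i_k$, put $e_w=e_{i_1}\otimes\dots\otimes e_{i_k}$. The $e_w$ span the polynomials in the $s_j$. If $\ell_jx=e_j\otimes x$ and $r_jx=x\otimes e_j$, then left multiplication by $s_j$ is $\ell_j+\ell_j^*$.

We will often use the following form of the Cauchy--Schwarz inequality.
\begin{itemize}
\item[(CS)] Multiply finitely many kernels and integrate out some of their variables in pairs, no pair lying within one kernel. Then the norm of the result is at most the product of the norms.
\end{itemize}
It is proved by merging two kernels at a time along all their common variables.

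\begin{definition}
A \emph{Wigner vector} of order at most $n$ is a tuple $F=(F_1,\dots,F_d)$ with $F_i=I_{n_i}(f_i)$, $1\le n_i\le n$, $f_i=f_i^*$ and $\varphi(F_iF_j)=\delta_{ij}$.
\end{definition}

For such a vector, $\varphi(F_i^2F_j^2)=\norm{F_iF_j}^2=\sum_p\norm{f_i\cont{p}f_j}^2$. The term $p=0$ equals $1$, and a term with $p=n_i=n_j$ equals $\delta_{ij}$. Thus the gap \eqref{gap} is
\begin{equation}\label{gapformula}
\Delta=\sum_{i,j=1}^d\ \sum_{\substack{1\le p\le n_i\wedge n_j\\ p<n_i\vee n_j}}\norm{f_i\cont{p}f_j}^2 .
\end{equation}
Let $0<p<n_j$ and $A\eta=f_j\cont{p}\eta$ for $\eta\in H^{\otimes p}$. The Hilbert--Schmidt norm of $AA^*$ is $\norm{f_j\cont{p}f_j}\le\Delta^{1/2}$. This and mirror symmetry give
\begin{equation}\label{block}
\norm{f_j\cont{p}\eta}\le\Delta^{1/4}\norm\eta,\qquad \norm{\eta\cont{p}f_j}\le\Delta^{1/4}\norm\eta\qquad(0<p<n_j).
\end{equation}
Tensoring with the identity, the same bound holds when a proper initial or final block of variables of $f_j$ is contracted with any $p$ variables of a longer kernel.

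For $1\le p\le\infty$, the free Wasserstein distance $W_p(X,Y)$ of \cite{BV01} between self-adjoint tuples is, in our normalization, the infimum of $\max_i\norm{X_i'-Y_i'}_{L^p}$ over all copies $X'$ of $X$ and $Y'$ of $Y$ in a common tracial $W^*$-probability space.

\subsection{Analytic elements}
For $0<a\le1$, let $\Fo_a$ be the space of those $x\in\Fo$ for which
\begin{equation*}
\norm x_a^2=\sum_{k\ge0}\ee^{2ak}\norm{x^{(k)}}^2<\infty .
\end{equation*}
For tuples, the squares of the Hilbert norms of the components are added. Since $\norm{x^{(k)}}\le\ee^{-ak}\norm x_a$,
\begin{equation}\label{cauchy}
\sum_k(k+1)^q\ee^{(a-\sigma)k}\norm{x^{(k)}}\le C_q\,\sigma^{-q-1}\norm x_a\qquad(0<\sigma\le a).
\end{equation}
Put $\An=\bigcup_a\Fo_a$, and say that a sequence converges in $\An$ if it converges in some $\Fo_a$. Every element of $\An$ is a limit of polynomials in this sense. By \eqref{product} and the identity
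\begin{equation}\label{clebsch}
\sum_{p=0}^{k\wedge l}(k+l-2p+1)=(k+1)(l+1),
\end{equation}
the norms $\sum_k(k+1)\ee^{ak}\norm{x^{(k)}}$ are submultiplicative and dominate $\opn x$. Hence $\An$ is a $*$-algebra with continuous multiplication, and convergence in $\An$ implies convergence in operator norm. The norm closure of $\An$ is $\mathscr C=C^*(s_j:j\ge1)$. All generated algebras are taken to be unital.

\begin{definition}
For a self-adjoint tuple $G$ in $\An$, let $\An(G)$ be the smallest subalgebra of $\An$ which contains $G$ and is closed under convergence of sequences in $\An$. A trace-preserving $*$-automorphism $\alpha$ of $\A$ is \emph{analytic} if for each $a$ there is $b>0$ such that $\norm{\alpha^{\pm1}(x)}_b\le\norm x_a$ for all $x\in\Fo_a$.
\end{definition}

The algebra $\An(G)$ is a norm dense $*$-subalgebra of $C^*(G)$. The algebra $\An(s)$ consists of the $x\in\An$ with $x^{(k)}\in E^{\otimes k}$ for all $k$. Analytic automorphisms form a group, preserve $\mathscr C$, and satisfy $\alpha(\An(G))=\An(\alpha(G))$. An orthogonal transformation of $L^2(\R_+;\R)$, applied in every variable, induces an analytic automorphism which preserves all the norms $\norm\cdot_a$.

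\subsection{Bi-integrals and free difference quotients}\label{bi}
On $\A\otimes\A$, put $(A\otimes B)\sharp(C\otimes D)=AC\otimes DB$. The biproduct formula \cite[Theorem 3.5]{BC} states that
\begin{equation*}
I_p\otimes I_q(f)\,\sharp\, I_{p'}\otimes I_{q'}(g)=\sum_{t=0}^{p\wedge p'}\sum_{u=0}^{q\wedge q'}I_{p+p'-2t}\otimes I_{q+q'-2u}(f\cont{t,u}g).
\end{equation*}
The bicontraction $f\cont{t,u}g$ pairs $t+u$ variables of $f$ with variables of $g$, so its norm is at most $\norm f\norm g$. By \eqref{clebsch}, the series $U=\sum I_p\otimes I_q(U_{p,q})$ with
\begin{equation*}
\norm U_\B=\sum_{p,q}(p+1)(q+1)\norm{U_{p,q}}<\infty
\end{equation*}
form a unital Banach algebra $\B$ under $\sharp$.

The component of the free gradient along $e_j$ is the free difference quotient $\partial_je_w=\sum_{w=ujv}e_u\otimes e_v$; see \cite{BS}. It satisfies
\begin{equation}\label{leibniz}
\partial_j(xy)=(1\otimes y)\sharp\partial_jx+(x\otimes1)\sharp\partial_jy .
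\end{equation}
By \eqref{cauchy}, $\norm{\partial_jx}_\B\le\sum_k(k+1)^3\norm{x^{(k)}}\le C_a\norm x_a$. So $\partial_j$ is continuous from $\An$ to $\B$, and \eqref{leibniz} holds on $\An$. For each $U\in\B$, the map $x\mapsto\partial_jx\,\sharp\,U$ also satisfies \eqref{leibniz}.

\section{Main results}\label{results}

\subsection{Block contractions and flows of automorphisms}
Let $K\colon H^{\otimes p}\to H^{\otimes q}$ be bounded, with $p,q\ge1$. Define $\Lambda(K)$ on $H^{\otimes k}$ by applying $K$ to each block of $p$ consecutive variables:
\begin{equation*}
\Lambda(K)=\sum_{i=0}^{k-p}1^{\otimes i}\otimes K\otimes1^{\otimes(k-p-i)} .
\end{equation*}

\begin{definition}
For $\xi\in H^{\otimes m}$, put
\begin{equation*}
D_\xi=\sum_{p=1}^{m-1}\Lambda(K_p^\xi),\qquad K_p^\xi\eta=\eta\cont{p}\xi-\xi\cont{p}\eta\quad(\eta\in H^{\otimes p}).
\end{equation*}
For $\xi\in\An$, put $D_\xi=\sum_mD_{\xi^{(m)}}$ and $|\xi|_a=2\sum_mm^2\ee^{am}\norm{\xi^{(m)}}$.
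\end{definition}

The summand of $D_\xi$ with indices $(m,p)$ maps $H^{\otimes k}$ to $H^{\otimes k'}$, where $k'=k+m-2p$. For $k\ge p$ its norm is at most
\begin{equation}\label{entries}
2(k-p+1)\norm{\xi^{(m)}}\le2(k\wedge k')\norm{\xi^{(m)}} .
\end{equation}
As $k\ee^{-\sigma k}\le1/(\ee\sigma)$, it follows that
\begin{equation}\label{Dbound}
\norm{D_\xi x}_b\le\frac{|\xi|_b}{\ee(a-b)}\norm x_a\qquad(0<b<a).
\end{equation}

The vector fields $((\ell_j^*-r_j^*)\xi)_j$ are those of Voiculescu \cite{Voi02}. The next lemma shows that $D_\xi$ is the corresponding derivation, which therefore obeys \eqref{Dbound} however many variables are involved.

\begin{lemma}\label{derivation}
For $\xi\in\An$, the map $D_\xi$ is a derivation of $\An$, and
\begin{equation*}
D_\xi s_j=(\ell_j^*-r_j^*)\xi,\qquad \varphi\circ D_\xi=0,\qquad (D_\xi x)^*=-D_{\xi^*}x^* .
\end{equation*}
\end{lemma}

\begin{proof}
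The three identities follow from the definition, the last because $(\eta\cont{p}\xi)^*=\xi^*\cont{p}\eta^*$. By \eqref{Dbound}, it suffices to prove the Leibniz rule on polynomials and for $\xi=e_{i_1\cdots i_m}$ with $m\ge2$. For this it is enough that $[D_\xi,\ell_j+\ell_j^*]$ be left multiplication by $D_\xi s_j$.

Let $\widehat K=K\otimes1$ act on the first $p$ variables, and vanish on kernels with fewer variables. Then $\Lambda(K)=\widehat K+\sum_i\ell_i\Lambda(K)\ell_i^*$, so
\begin{equation*}
[\Lambda(K),\ell_j+\ell_j^*]=\widehat K\ell_j-\ell_j^*\widehat K .
\end{equation*}
For $K=K_p^\xi$ we have $\widehat K=B_p-A_p$, where
\begin{equation*}
A_p=\ell_{i_1}\cdots\ell_{i_{m-p}}\ell^*_{i_{m-p+1}}\cdots\ell^*_{i_m},\qquad
B_p=\ell_{i_{p+1}}\cdots\ell_{i_m}\ell^*_{i_1}\cdots\ell^*_{i_p}.
\end{equation*}
Put $Q_p=\delta_{j,i_p}\ell_{i_{p+1}}\cdots\ell_{i_m}\ell^*_{i_1}\cdots\ell^*_{i_{p-1}}$. Then $B_p\ell_j=Q_p$ and $\ell_j^*B_p=Q_{p+1}$. The terms $B_p$ therefore contribute $Q_1-Q_m$ to the commutator. Write $\mathsf L(x)$ for left multiplication by $x$. The product formula \eqref{product} gives
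\begin{equation*}
\sum_{p=1}^{m-1}A_p\ell_j=\mathsf L(r_j^*\xi)-Q_m,\qquad
\sum_{p=1}^{m-1}\ell_j^*A_p=\mathsf L(\ell_j^*\xi)-Q_1 .
\end{equation*}
The terms $Q_1$ and $Q_m$ cancel, and the commutator equals $\mathsf L(\ell_j^*\xi-r_j^*\xi)$.
\end{proof}

We exponentiate $D_\xi$ by means of analytic vectors, as in \cite{Voi02}. Long times are controlled by an energy estimate with shrinking radius, a device familiar from the Euler equations \cite{LO}.

\begin{lemma}\label{flow}
Let $\xi=-\xi^*$ and $|\xi|_a\le L<\infty$. There is a one-parameter group $(\alpha_t)$ of analytic automorphisms such that, for $0<b\le a$ and $x\in\Fo_b$,
\begin{equation}\label{flowbound}
\alpha_t(x)-x=\int_0^t\alpha_u(D_\xi x)\,du,\qquad \norm{\alpha_t(x)}_{b\ee^{-L|t|}}\le\norm x_b .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{derivation}, $D=D_\xi$ is a $*$-derivation with $\varphi\circ D=0$, so it is skew-symmetric on $\An$. Applying \eqref{Dbound} $k$ times, with a loss of radius $a/2k$ each time, gives $\norm{D^kx}_{a/2}\le k!\,(2L/a)^k\norm x_a$. By Nelson's theorem on analytic vectors, the closure $\overline D$ generates a unitary group $(U_t)$ on $\Fo$.

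If $x$ is a polynomial and $2L|t|<a$, then $U_tx=\sum_kt^kD^kx/k!$, and the series converges absolutely in operator norm. The Leibniz rule gives $U_t(xy)=(U_tx)(U_ty)$ for polynomials $x,y$, that is, $U_t\mathsf L(x)U_t^*=\mathsf L(U_tx)$. So conjugation by $U_t$ maps $\A$ into itself for small $|t|$, and then for all $t$. Since $U_t1=1$, it is a trace-preserving automorphism $\alpha_t$ with $\alpha_t(x)=U_tx$. The integral formula follows.

For the estimate we may take $t\ge0$. Fix $N$, let $\nu$ act on $H^{\otimes k}$ as the scalar $\nu_k=k\wedge N$, and put $V=\ee^{2\rho\nu}$ with $0<\rho\le a$. If $|k-k'|\le m$, then
\begin{equation*}
|\ee^{2\rho\nu_k}-\ee^{2\rho\nu_{k'}}|\le2\rho m\,\ee^{\rho m}\,\ee^{\rho(\nu_k+\nu_{k'})}.
\end{equation*}
The left side vanishes unless $k\wedge k'<N$, and in that case $k\wedge k'\le\sqrt{\nu_k\nu_{k'}}$. By \eqref{entries} and the Cauchy--Schwarz inequality, every $y\in\An$ therefore satisfies
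\begin{equation*}
|\langle VDy,y\rangle+\langle Vy,Dy\rangle|=|\langle[V,D]y,y\rangle|\le2\rho L\,\langle\nu Vy,y\rangle .
\end{equation*}
As $V$ and $\nu$ are bounded, the inequality between the outer terms extends to the domain of $\overline D$. With $\rho=b\ee^{-Lt}$, it shows that $\langle\ee^{2\rho\nu}U_tx,U_tx\rangle$ is non-increasing in $t$. Now let $N\to\infty$.
\end{proof}

These flows already give an approximate version of the main theorem.

\begin{proposition}\label{rotation}
There are $a,C>0$, depending only on $n$ and $d$, such that for every Wigner vector $F$ of order at most $n$ with $\Delta\le1$, some analytic automorphism $\gamma$ satisfies $\norm{\gamma(F)-s}_a\le C\Delta^{1/4}$.
\end{proposition}

\begin{proof}
If $\Delta=0$, then all $n_i=1$ by \eqref{block}, and an orthogonal transformation suffices. Assume $\Delta>0$. Let $g_i$ be the projection of $f_i$ on the tensors in $e_1,\dots,e_N$, with $N$ so large that $\norm{f_i-g_i}\le\Delta^{1/4}$. The $g_i$ are mirror-symmetric and satisfy \eqref{block}, and $|\langle g_i,g_j\rangle-\delta_{ij}|\le\Delta^{1/2}$. Put $h_i=e_{N+i}$.

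Fix $1\le q\le n$, and let $D$ and $(\alpha_t)$ be the derivation and the flow of
\begin{equation*}
\xi=\frac12\sum_{j:\,n_j=q}(h_j\otimes g_j-g_j\otimes h_j)=-\xi^* .
\end{equation*}
We have $|\xi|_1\le L$ with $L=L(n,d)$. By Lemma \ref{derivation}, $Dh_i=g_i$ if $n_i=q$, and $Dh_i=0$ otherwise. If $\eta\in H^{\otimes p}$ is a tensor in $e_1,\dots,e_N$ and $1\le p\le q$, then
\begin{equation*}
K_p^\xi\eta=-\frac12\sum_{j:\,n_j=q}\Big((\eta\cont{p}g_j)\otimes h_j+h_j\otimes(g_j\cont{p}\eta)\Big).
\end{equation*}
For $p<q$ this has norm at most $d\Delta^{1/4}\norm\eta$. The term $p=q$ contributes nothing to $Dg_i$ if $n_i<q$, and contributes $-\sum_j\langle g_i,g_j\rangle h_j$ if $n_i=q$. All kernels involved have at most $2n$ variables. Hence
\begin{equation*}
\norm{Dg_i}_1\le C\Delta^{1/4}\quad(n_i<q),\qquad \norm{Dg_i+h_i}_1\le C\Delta^{1/4}\quad(n_i=q).
\end{equation*}
When $n_i=q$,
\begin{equation*}
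\frac{d}{dt}\,\alpha_{-t}(\sin t\;g_i+\cos t\;h_i)=-\sin t\;\alpha_{-t}(Dg_i+h_i).
\end{equation*}
Put $\gamma_q=\alpha_{-\pi/2}$ and $\lambda=\ee^{-\pi L/2}$. By \eqref{flowbound}, up to errors of size $C\Delta^{1/4}$ in $\Fo_\lambda$, the map $\gamma_q$ sends $g_i$ to $h_i$ if $n_i=q$ and fixes $g_i$ if $n_i<q$. It fixes $h_i$ if $n_i>q$, and it maps each $\Fo_b$ contractively into $\Fo_{\lambda b}$.

Applying $\gamma_n$ first and $\gamma_1$ last, we get $\norm{\gamma_1\cdots\gamma_n(F_i)-h_i}_{\lambda^n}\le C\Delta^{1/4}$. Finally, compose with a permutation of the basis which sends $h_i$ to $e_i$.
\end{proof}

\subsection{Diagrams, substitution and cumulants}
In this subsection, $G=s+R$ is a self-adjoint $d$-tuple in $\Fo_a$. We regard $R^{(m)}=(R_i^{(m)})_{i\le d}$ as one tensor in $\mathbb C^d\otimes H^{\otimes m}$.

\begin{definition}
A \emph{diagram} has vertices $1,\dots,k$. Each vertex is either \emph{plain}, with one leg, or \emph{marked}, with any number $m\ge0$ of legs. The legs are placed on a line in the order of their vertices, and some of them are joined in pairs. Pairs do not cross, no pair lies within one vertex, and no pair passes over an unpaired leg. The pairs divide the vertices into connected components. A diagram, or a component, is \emph{closed} if it has no unpaired leg.
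\end{definition}

Let $\pi$ be a diagram and $w=i_1\cdots i_k$ a word in $\{1,\dots,d\}$. Place $e_{i_v}$ at each plain vertex $v$, place $R^{(m)}_{i_v}$ at each marked vertex $v$ with $m$ legs, and integrate out the paired variables. Call the result $T_\pi e_w$, and extend $T_\pi$ linearly to $E^{\otimes k}$. Iterating \eqref{product} gives
\begin{equation}\label{expansion}
G_w:=G_{i_1}\cdots G_{i_k}=\sum_\pi T_\pi e_w ,
\end{equation}
and the sum converges absolutely in $\Fo_b$ for $b<a$. The closed diagrams add up to $\varphi(G_w)$. A closed diagram amounts to a non-crossing partition of the vertices together with a connected closed diagram on each block. By the moment-cumulant formula, the free cumulants are therefore
\begin{equation}\label{cumulant}
\kappa_k(G_{i_1},\dots,G_{i_k})=\sum_{\pi\text{ connected and closed}}T_\pi e_w .
\end{equation}

Let $\Pi_{k,r}$ be the set of diagrams with $k$ vertices, $r$ of them marked, in which no pair joins two plain vertices. If the marked vertices have $m_1,\dots,m_r$ legs, put $|\pi|=\sum_jm_j$.

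\begin{lemma}\label{count}
Let $0<\sigma\le1$, $0<b<a$ and $\rho=\sum_m(m+1)^2\ee^{bm}\norm{R^{(m)}}$. Then
\begin{equation*}
\sum_{\pi\in\Pi_{k,r}}\ee^{b|\pi|}\opn{T_\pi}\le\ee^{\sigma k}(2/\sigma)^{3r+3}\rho^r .
\end{equation*}
\end{lemma}

\begin{proof}
For $\eta\in E^{\otimes k}$, the kernel $T_\pi\eta$ is a contraction of $\eta,R^{(m_1)},\dots,R^{(m_r)}$. No two plain vertices are joined, so none of these tensors is contracted with itself. By (CS), $\opn{T_\pi}\le\prod_j\norm{R^{(m_j)}}$.

Call a paired leg opening or closing according as its partner lies to its right or to its left. The pairs are determined by the types of the legs. An opening leg is never immediately followed by an unpaired leg, nor an unpaired leg by a closing one. An opening leg immediately followed by a closing one is paired with it. Hence the types appear in the order closing, unpaired, opening within each marked vertex, and also within each of the $r+1$ (possibly empty) runs of plain vertices.

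A marked vertex with $m$ legs thus has at most $(m+1)^2$ patterns. The runs, including their lengths, are described by $3r+3$ non-negative integers with sum at most $k$. There are at most $\ee^{\sigma k}(1-\ee^{-\sigma})^{-3r-3}$ such choices, and $1-\ee^{-\sigma}\ge\sigma/2$.
\end{proof}

The next lemma replaces $s$ by $G$ in an analytic function of $s$.

\begin{lemma}\label{substitution}
There are absolute constants $c,C>0$ with the following property. Let $0<2\sigma<a$ and $\norm R_a\le c\sigma^6$. For every self-adjoint $\eta\in\An(s)\cap\Fo_a$ there is a self-adjoint $\widetilde\eta\in\An(G)$ with
\begin{equation*}
\norm{\widetilde\eta-\eta}_{a-2\sigma}\le C\sigma^{-10}\norm R_a\norm\eta_a .
\end{equation*}
\end{lemma}

\begin{proof}
Let $T=\sum T_\pi$, the sum being over the diagrams with no closed component, and let $T1=1$. We claim that each $Te_w$ is a polynomial in $G$. (It is the free Appell polynomial of \cite{Ans}.)

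In a diagram of \eqref{expansion}, let $V$ be the set of vertices whose component is not closed. If a pair of one component passes over a vertex of another, the whole second component lies under that pair and is closed. So a pair of a closed component never passes over a vertex of $V$. The diagram thus consists of a diagram on $V$ with no closed component, and an arbitrary closed diagram on each maximal interval $J$ of the complement of $V$. This gives
\begin{equation*}
G_w=\sum_{V\subset\{1,\dots,k\}}\Big(\prod_J\varphi(G_{w|J})\Big)\,Te_{w|V},
\end{equation*}
and the claim follows by induction on $k$.

Two joined plain vertices form a closed component, so each diagram in $T$ belongs to some $\Pi_{k,r}$. For $r=0$ it is the identity. In general, $T_\pi\eta^{(k)}$ has at most $k+|\pi|$ variables. Apply Lemma \ref{count} with $b=a-2\sigma$. By \eqref{cauchy}, $\rho\le C\sigma^{-3}\norm R_a$, so $8\rho/\sigma^3\le1/2$ if $c$ is small. Summing over $r\ge1$,
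\begin{equation*}
\norm{T\eta^{(k)}-\eta^{(k)}}_b\le C\sigma^{-9}\norm R_a\,\ee^{(a-\sigma)k}\norm{\eta^{(k)}} .
\end{equation*}
By \eqref{cauchy}, the series $\sum_kT\eta^{(k)}$ converges in $\Fo_b$ to an element of $\An(G)$ which satisfies the required bound. Let $\widetilde\eta$ be its real part.
\end{proof}

We now isolate the part of $R$ which affects the law of $G$ to first order.

\begin{definition}
Identify $R^{(k-1)}$ with $u_k=\sum_{i\le d}e_i\otimes R_i^{(k-1)}$. Project $u_k$ on $E^{\otimes k}$ and average over the $k$ cyclic permutations of the variables, to obtain $\overline u_k$. The tuple $\overline R$ corresponding to $(\overline u_k)_{k\ge1}$ is the \emph{cyclic part} of $R$.
\end{definition}

The map $R\mapsto\overline R$ is an orthogonal projection in each degree, and $\overline R_i\in\An(s)$. Self-adjointness of $R$ means that $u_k$ is invariant under complex conjugation combined with the reflection of the $k$-cycle that fixes the first position. Reflections normalize rotations, so $\overline R$ is self-adjoint too.

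Regard $\kappa_k(G)$ as an array in $\ell^2(\{1,\dots,d\}^k)$, and put
\begin{equation*}
\Theta(G)=\sum_{k\ge1}\ee^k\norm{\kappa_k(G)-\kappa_k(s)} .
\end{equation*}
This quantity depends only on the law of $G$.

\begin{lemma}\label{cyclic}
There are $c_a,C_a>0$ such that $\norm R_a\le c_a$ implies
\begin{equation*}
\norm{\overline R}_{a/2}\le\Theta(G)+C_a\norm R_a^2 .
\end{equation*}
\end{lemma}

\begin{proof}
In \eqref{cumulant}, the diagrams with no marked vertex give $\kappa_k(s)$. If $t$ is the only marked vertex, all other vertices are joined to it. The value of the diagram is then the coefficient of $u_k$ at the word $i_t\cdots i_1i_k\cdots i_{t+1}$. Summing over $t$ gives the coefficient of $k\overline u_k$ at $i_k\cdots i_1$.

A connected closed diagram with $r\ge2$ marked vertices belongs to $\Pi_{k,r}$. It has at least $r-1$ pairs between marked vertices, so $|\pi|\ge(k-r)+2(r-1)\ge k$. The $\ell^2$-norm of $(T_\pi e_w)_w$ is $\opn{T_\pi}$. Lemma \ref{count}, with $b=3a/4$ and $\sigma=a/8$, now yields
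\begin{equation*}
k\norm{\overline u_k}\le\norm{\kappa_k(G)-\kappa_k(s)}+C_a\,\ee^{-5ak/8}\norm R_a^2 .
\end{equation*}
Multiply by $\ee^{ak/2}$ and sum over $k$.
\end{proof}

For a Wigner vector, put $\mathbf M(F)=\max_{i,j,l}|\varphi(F_iF_jF_l)|+\Delta$.

\begin{lemma}\label{theta}
There are $c,C>0$, depending only on $n$ and $d$, such that every Wigner vector of order at most $n$ with $\Delta\le c$ satisfies $\Theta(F)\le C\sqrt\Delta$. If $n_1=\dots=n_d$, then $\Theta(F)\le C\,\mathbf M(F)$.
\end{lemma}

\begin{proof}
The terms $k=1,2$ of $\Theta(F)$ vanish. Let $k\ge3$. As in \eqref{cumulant}, $\kappa_k(F_{i_1},\dots,F_{i_k})$ is a sum over connected closed diagrams in which vertex $v$ carries $f_{i_v}$. Such a diagram is determined by the number of closing legs at each vertex, so there are at most $(n+1)^k$ of them. Fix one, with value $z$.

Call two vertices neighbors if a pair joins them. Since pairs do not cross, the legs of a vertex leading to a given neighbor are consecutive. If we choose disjoint couples of neighbors and first carry out all contractions within each couple, then (CS) bounds $|z|$ by the product of the norms of these contractions. We make three such choices.

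\emph{(a) $|z|\le\Delta^{1/2}$.} This is the argument of \cite{KNPS}. Some pair joins adjacent legs, belonging to vertices $v$ and $v+1$. The pairs between these two vertices form a nested contraction. It does not exhaust both kernels, since the diagram is connected and $k\ge3$. So it occurs in \eqref{gapformula}.

\emph{(b) $|z|\le\Delta^{k/(24n^2)}$.} Call a couple of neighbors thin if, for one of the two, the legs leading to the other form a proper initial block. By \eqref{block}, its contraction has norm at most $\Delta^{1/4}$. A vertex with at least two neighbors belongs to a thin couple, and every other vertex is the neighbor of such a vertex. Take a maximal family of disjoint thin couples, say $\mu$ of them. Every vertex is within graph distance two of a chosen vertex. Hence $k\le2\mu(1+n+n^2)\le6n^2\mu$, and $|z|\le\Delta^{\mu/4}$ gives the claim.

\emph{(c) $|z|\le\Delta$ if the orders are equal and $k\ge4$.} Delete the pairs between the vertices $v$ and $v+1$ of (a), together with their legs. Both vertices keep some legs, because their orders are equal. Place the remaining legs on a circle. They carry a non-crossing pairing with at least two pairs, so at least two pairs join cyclically adjacent legs. Either one of these avoids $v$ and $v+1$, or they join $v-1$ to $v$ and $v+1$ to $v+2$, with indices modulo $k$. In both cases the diagram has two disjoint couples whose contractions occur in \eqref{gapformula}.

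For $k\ge48n^2$, (b) gives $|z|\le\Delta\cdot\Delta^{k/(48n^2)}$. These $k$ contribute at most $\Delta\sum_k\big(\ee\sqrt d\,(n+1)\Delta^{1/(48n^2)}\big)^k\le\Delta$ to $\Theta(F)$ if $c$ is small. For the finitely many other $k$, use (a). If the orders are equal, use instead (c) and $\kappa_3(F_i,F_j,F_l)=\varphi(F_iF_jF_l)$.
\end{proof}

\subsection{A local normal form}
Up to a quadratic error, everything but the cyclic part of a perturbation can be removed by an automorphism.

\begin{lemma}\label{straighten}
There are absolute constants $c,C>0$ with the following property. Let $0<2\sigma<a$ and let $R$ be a self-adjoint $d$-tuple with $\eps=\norm R_a\le c\sigma^5$. Then there is $\xi=-\xi^*$ with $|\xi|_{a-\sigma}\le C\sigma^{-4}\eps$ whose flow satisfies
\begin{equation*}
\norm{\alpha_1(s+R)-s-\overline R}_{a-2\sigma}\le C\sigma^{-5}\eps^2 .
\end{equation*}
\end{lemma}

\begin{proof}
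Put $v=R-\overline R$, so that $\norm v_a\le\eps$, and let $y_m=\sum_{i\le d}e_i\otimes v_i^{(m-1)}$. The operator $Z=\sum_{i\le d}\ell_ir_i^*$ has norm at most one on $E\otimes H^{\otimes(m-1)}$. It acts on $E^{\otimes m}$ as the cyclic rotation. The orthogonal complement of $E^{\otimes m}$ is invariant, and $Z^m=0$ there, since each basis word in it contains a letter larger than $d$.

Split $y_m=y'+y''$ accordingly. By the definition of $\overline R$, $\sum_{t<m}Z^ty'=0$. Therefore
\begin{equation*}
\zeta^{(m)}=\sum_{t=0}^{m-1}\Big(1-\frac{t+1}m\Big)Z^ty'+\sum_{t=0}^{m-1}Z^ty''
\end{equation*}
satisfies $(1-Z)\zeta^{(m)}=y_m$ and $\norm{\zeta^{(m)}}\le m\norm{y_m}$. Applying $\ell_i^*$ gives $D_\zeta s_i=(\ell_i^*-r_i^*)\zeta=v_i$ for $i\le d$. Put $\xi=(\zeta^*-\zeta)/2$. As $v$ is self-adjoint, Lemma \ref{derivation} gives $D_\xi s=-v$. By \eqref{cauchy}, $L:=|\xi|_{a-\sigma}\le C\sigma^{-4}\eps$.

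If $c$ is small, then $L\le\sigma$ and $(a-\sigma)\ee^{-L}\ge a-2\sigma$. By \eqref{flowbound} and \eqref{Dbound},
\begin{equation*}
\norm{\alpha_t(x)-x}_{a-2\sigma}\le L\sigma^{-1}\norm x_a\qquad(0\le t\le1).
\end{equation*}
Since $\alpha_1(s)=s-\int_0^1\alpha_t(v)\,dt$, we have
\begin{equation*}
\alpha_1(s+R)-s-\overline R=\big(\alpha_1(R)-R\big)-\int_0^1\big(\alpha_t(v)-v\big)\,dt ,
\end{equation*}
and the estimate follows.
\end{proof}

In the next statement, $G$ may depend on all the variables $s_j$, $j\ge1$.

\begin{proposition}\label{local}
For $0<a\le1$ and $d\ge1$ there are $c,C>0$ with the following property. If $G$ is a self-adjoint $d$-tuple with $\eps=\norm{G-s}_a\le c$, then some analytic automorphism $\beta$ satisfies
\begin{equation*}
\An(\beta(G))=\An(s),\qquad\norm{\beta(G)-s}_{a/30}\le C\eps .
\end{equation*}
\end{proposition}

\begin{proof}
\emph{Step 1: the iteration.} Put $\sigma_k=2^{-k-4}a$, $a_0=a$ and $a_{k+1}=a_k-4\sigma_k$, so that $a_k>a/2$. Start from $G^0=G$. Given $G^k=s+R^k$, put
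\begin{equation*}
\eps_k=\norm{R^k}_{a_k},\qquad\theta_k=C_0\sigma_k^{-10}\eps_k,
\end{equation*}
where $C_0$ is a large absolute constant. Suppose $\theta_k\le1/2$.

Lemma \ref{straighten} provides $\xi_k$ with $|\xi_k|_{a/2}\le\theta_k$. Let $\gamma_k$ be its time-one map. In $\Fo_{a_k-2\sigma_k}$, the tuple $\gamma_k(G^k)$ is within $C\sigma_k^{-5}\eps_k^2$ of $s+\overline{R^k}$, and hence within $2\eps_k$ of $s$. Apply Lemma \ref{substitution} to this tuple and to the components of $\overline{R^k}$. It gives a self-adjoint tuple $Y^k$ in $\An(\gamma_k(G^k))$ with $\norm{Y^k-\overline{R^k}}_{a_{k+1}}\le C\sigma_k^{-10}\eps_k^2$. Put $G^{k+1}=\gamma_k(G^k)-Y^k$. Then
\begin{equation}\label{step}
\An(G^{k+1})\subset\gamma_k(\An(G^k)),\qquad\eps_{k+1}\le C\sigma_k^{-10}\eps_k^2,
\end{equation}
with $C$ absolute. If $C_0\ge2^{10}C$, this gives $\theta_{k+1}\le\theta_k^2$. Choose $c$ so that $\theta_0\le1/2$. The construction then continues indefinitely, $\eps_k\to0$, and $\sum_k\theta_k\le2\theta_0\le1$.

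\emph{Step 2: convergence.} Put $\beta_k=\gamma_{k-1}\cdots\gamma_0$ and let $b\le a/2$. By \eqref{flowbound} and \eqref{Dbound},
\begin{equation*}
\norm{\beta_k^{\pm1}(x)}_{b/\ee}\le\norm x_b,\qquad
\norm{\gamma_k^{\pm1}(x)-x}_{b/(2\ee)}\le\theta_kb^{-1}\norm x_b .
\end{equation*}
We have $\beta_{k+1}-\beta_k=(\gamma_k-1)\beta_k$ and $\beta_{k+1}^{-1}-\beta_k^{-1}=\beta_k^{-1}(\gamma_k^{-1}-1)$. As $2\ee^2<15$, it follows that
\begin{equation}\label{increments}
\norm{\beta_{k+1}^{\pm1}(x)-\beta_k^{\pm1}(x)}_{b/15}\le\ee\,\theta_kb^{-1}\norm x_b .
\end{equation}
So $\beta_k$ and $\beta_k^{-1}$ converge pointwise in $\An$. Being isometries of $\mathscr C$, they converge pointwise in norm on $\mathscr C$, to mutually inverse trace-preserving automorphisms. The limit $\beta$ of $\beta_k$ therefore extends to $\A$. It is analytic by the uniform bound above, and \eqref{increments} gives $\norm{\beta(G)-s}_{a/30}\le C\eps$.

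By \eqref{step}, the components of $\beta_k^{-1}(G^k)$ lie in $\An(G)$. They converge in $\Fo_{a/30}$ to those of $\beta^{-1}(s)$. Writing $X=\beta(G)$, we obtain $\An(s)\subset\An(X)$.

\emph{Step 3: the reverse inclusion.} By Section \ref{bi}, the matrix $J=(\partial_lX_i)_{i,l\le d}$ is within $C\eps$ of the identity in $M_d(\B)$. It is thus invertible if $c$ is small. Fix $j>d$, and let $U_1,\dots,U_d\in\B$ solve $\sum_l\partial_lX_i\,\sharp\,U_l=\partial_jX_i$ for $i\le d$. The map
\begin{equation*}
\mathfrak d(x)=\partial_jx-\sum_{l\le d}\partial_lx\,\sharp\,U_l
\end{equation*}
is continuous on $\An$, satisfies \eqref{leibniz} and vanishes on $X$. Hence it vanishes on $\An(X)$. By Step 2, $0=\mathfrak d(s_l)=-U_l$ for $l\le d$, and so $\partial_jX_i=0$. This says that no word containing the letter $j$ occurs in $X_i$. As $j>d$ was arbitrary, $X_i\in\An(s)$.
\end{proof}

\subsection{Rigid Fourth Moment Theorems}
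We can now prove the main result.

\begin{theorem}\label{main}
For $n,d\ge1$ there are $a,c,C>0$ with the following property. For every Wigner vector $F=(F_1,\dots,F_d)$ of order at most $n$ with $\Delta\le c$, there is an analytic automorphism $\alpha$ of $\A$ such that:
\begin{enumerate}[(i)]
\item $\An(\alpha(F))=\An(s)$. Consequently, $\alpha(C^*(F))=C^*(s)$, $\alpha(W^*(F))=W^*(s)$, and
\begin{equation*}
\A=W^*(F)*W^*\big(\alpha^{-1}(s_j):j>d\big).
\end{equation*}
\item Both $\norm{\alpha(F)-s}_a$ and $\max_i\opn{\alpha(F_i)-s_i}$ are at most $C\sqrt\Delta$.
\item If $n_1=\dots=n_d$, then
\begin{equation*}
C^{-1}\mathbf M(F)\le W_1(F,s)\le W_\infty(F,s)\le\max_i\opn{\alpha(F_i)-s_i}\le C\,\mathbf M(F).
\end{equation*}
\end{enumerate}
\end{theorem}

\begin{proof}
Constants depend only on $n$ and $d$, and $c$ is taken small enough for each step. By Proposition \ref{rotation}, an analytic automorphism carries $F$ to a tuple $G$ with $\norm{G-s}_b\le C\Delta^{1/4}$, where $b=b(n,d)$.

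Automorphisms that preserve the trace leave $\Theta$ unchanged. Lemma \ref{straighten} with $\sigma=b/4$, together with Lemmas \ref{cyclic} and \ref{theta}, gives an image $G'$ of $G$ under an analytic automorphism with
\begin{equation*}
\norm{G'-s}_{b/2}\le\Theta(F)+C\norm{G-s}_b^2\le C\sqrt\Delta .
\end{equation*}
Repeating this step gives an image $G''$ with $\norm{G''-s}_{b/4}\le\Theta(F)+C\Delta$.

Apply Proposition \ref{local} to $G''$, and let $\alpha$ be the composition of the four automorphisms. Then $\An(\alpha(F))=\An(s)$, and with $a=b/120$,
\begin{equation*}
\max_i\opn{\alpha(F_i)-s_i}\le C\norm{\alpha(F)-s}_a\le C'\big(\Theta(F)+\Delta\big).
\end{equation*}
Taking closures proves (i), since the $s_j$ are free and generate $\A$. Lemma \ref{theta} gives (ii) and the last inequality in (iii).

The two middle inequalities in (iii) hold by definition. For the first, note that all $F_i$ and $s_i$ have operator norm at most $n+1$. In any coupling we may replace one factor at a time in a monomial. This gives $|\varphi(F_iF_jF_l)|\le3(n+1)^2W_1(F,s)$ and $\Delta\le4d^2(n+1)^3W_1(F,s)$.
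\end{proof}

Recall from \cite{Voi98} that the conjugate variables of a tuple $X$ are the elements $\zeta_i\in L^2(W^*(X))$ with $\varphi(\zeta_iP(X))=\varphi\otimes\varphi\big((\partial_iP)(X)\big)$ for all non-commutative polynomials $P$. The free Fisher information is $\Phi^*(X)=\sum_i\norm{\zeta_i}^2$. If $\sum_i\varphi(X_i^2)=d$, the non-microstates free entropy $\chi^*$ satisfies \cite[Section 7]{Voi98}
\begin{equation}\label{stam}
\frac d2\log\frac{2\pi\ee d}{\Phi^*(X)}\le\chi^*(X)\le\frac d2\log(2\pi\ee)=\chi^*(s).
\end{equation}

\begin{corollary}
There are $c,C>0$, depending only on $n$ and $d$, such that every Wigner vector of order at most $n$ with $\Delta\le c$ satisfies
\begin{equation*}
0\le\Phi^*(F)-d\le C\Delta,\qquad0\le\chi^*(s)-\chi^*(F)\le C\Delta .
\end{equation*}
\end{corollary}

\begin{proof}
We may replace $F$ by $X=\alpha(F)$. By Theorem \ref{main}(ii), $J=(\partial_lX_i)_{i,l\le d}$ has an inverse within $C\sqrt\Delta$ of the identity in $M_d(\B)$. The derivation $x\mapsto\sum_l\partial_lx\,\sharp\,(J^{-1})_{li}$ sends $X_j$ to $\delta_{ij}1\otimes1$, so it sends $P(X)$ to $(\partial_iP)(X)$.

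Define $\operatorname{div}_l\colon\B\to\Fo$ by $\operatorname{div}_l(e_u\otimes e_v)=e_{vlu}$. This map has norm at most one and sends $1\otimes1$ to $s_l$. On basis words one checks that $\varphi\otimes\varphi(\partial_lx\,\sharp\,U)=\varphi(x\operatorname{div}_lU)$. The elements
\begin{equation*}
\zeta_i=\sum_{l\le d}\operatorname{div}_l\big((J^{-1})_{li}\big)
\end{equation*}
lie in $L^2(W^*(s))=L^2(W^*(X))$, and are therefore the conjugate variables of $X$. They satisfy $\norm{\zeta_i-s_i}\le C\sqrt\Delta$. Since $\varphi(\zeta_iX_i)=\varphi(X_i^2)=1$, we get $\Phi^*(X)-d=\sum_i\norm{\zeta_i-X_i}^2\le C\Delta$. The entropy bound follows from \eqref{stam}.
\end{proof}

\begin{remark}\hfill
\begin{enumerate}[1.]
\item Some smallness assumption is needed in (i). The integral $F=s_1^2-1$ has $\Delta=1$. Its algebra is properly contained in the maximal abelian algebra $W^*(s_1)$, so no automorphism carries one onto the other. The estimates in (ii) and (iii) hold for every value of $\Delta$, since for $\Delta>c$ one can take $\alpha=\mathrm{id}$ and enlarge $C$.
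\item The exponent in (ii) cannot be improved. For $F=N^{-1/2}\sum_{j\le N}(s_j^2-1)$, one has $\Delta=1/N$ and $\varphi(F^3)=\sqrt\Delta$.
\item The constants given by the proof deteriorate very quickly with $n$. We do not know whether the threshold $c$ in (i) can be chosen independently of $n$.
\end{enumerate}
\end{remark}

\section{Compactness of the Wigner chaos up to automorphisms}\label{compact}

We now turn to arbitrary sequences in $\mathcal P_n=\bigoplus_{k\le n}H^{\otimes k}$. On this space the $L^2$-norm and the operator norm are equivalent, by \eqref{product}. The idea is to write any sequence approximately as a polynomial in Wigner vectors with vanishing gap. Decompositions of this type are known for Gaussian polynomials \cite{DS,HMP}, and our use of an ultraproduct follows \cite{ESS}. The automorphisms of Section \ref{results} then turn the decomposition into norm convergence.

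\begin{theorem}\label{compactness}
Let $(F^m)_{m\ge1}$ be a bounded sequence of self-adjoint $d$-tuples in $\mathcal P_n$. There are a subsequence $(m_l)$, analytic automorphisms $\alpha_l$ and a self-adjoint $d$-tuple $F^\infty$ in $\mathcal P_n$ such that
\begin{equation*}
\max_i\opn{\alpha_l(F_i^{m_l})-F_i^\infty}\longrightarrow0 .
\end{equation*}
\end{theorem}

\begin{proof}
Fix a free ultrafilter $\omega$, and let $\mathcal H_k$ be the Hilbert space ultrapower of $H^{\otimes k}$. Adjoints, tensor products and contractions act termwise on representing sequences. So \eqref{product} makes the algebraic direct sum of the $\mathcal H_k$ a $*$-algebra, with multiplication continuous in bounded degrees. The sequence $(F^m)$ defines a tuple in $\mathcal H_{\le n}=\bigoplus_{k\le n}\mathcal H_k$.

For $k\ge1$, call $f\in\mathcal H_k$ \emph{primitive} if it is orthogonal to every $g\otimes h$ with $g\in\mathcal H_p$, $h\in\mathcal H_{k-p}$ and $0<p<k$. The primitive elements of order $k$ form a closed subspace, stable under adjoints.

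We claim that the products of primitive elements of total order at most $n$ span a dense subspace of $\mathcal H_{\le n}$. This is clear for $n=0$, the empty product being $1$. In general, $\mathcal H_n$ is the closed span of its primitive elements and of the tensors $g\otimes h$ above. Each $g\otimes h$ differs from the product $gh$ by an element of $\mathcal H_{\le n-1}$. Applying the induction hypothesis to this element, to $g$ and to $h$ proves the claim.

Only countably many primitive elements are needed to approximate $(F^m)$. In each order, choose an orthonormal basis of the closed real span of their real and imaginary parts. This gives an orthonormal sequence $g_1,g_2,\dots$ of self-adjoint primitive elements. It also gives $d$-tuples $P_l$ of polynomials of degree at most $n$ in $N_l$ variables, with $N_l$ non-decreasing, such that
\begin{equation}\label{approx}
\lim_{m\to\omega}\opn{F^m-P_l(g_1^m,\dots,g_{N_l}^m)}<2^{-l}.
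\end{equation}
Here $(g_i^m)_m$ is any representative of $g_i$, and the operator norm of a tuple is the maximum over its components.

Fix $l$. By the Gram--Schmidt process, we can choose the representatives so that $(g_1^m,\dots,g_{N_l}^m)$ is a Wigner vector for $\omega$-almost all $m$. Let $g_i$ have order $k$ and let $0<p<k$. The norm of the map $\eta\mapsto g_i^m\cont{p}\eta$ on $H^{\otimes p}$ is the supremum of $|\langle g_i^m,u\otimes v\rangle|$ over unit vectors $u\in H^{\otimes(k-p)}$ and $v\in H^{\otimes p}$. It tends to zero along $\omega$, because $g_i$ is primitive. The same holds for $\eta\mapsto\eta\cont{p}g_i^m$. Every contraction in \eqref{gapformula} uses a proper block of one of its two kernels. Hence $\Delta(g_1^m,\dots,g_{N_l}^m)\to0$ along $\omega$.

Proposition \ref{rotation} now gives analytic automorphisms $\alpha_{l,m}$ such that $\alpha_{l,m}(g_i^m)\to s_i$ in operator norm along $\omega$, for $i\le N_l$. Put $Y_j=P_j(s_1,\dots,s_{N_j})$, a tuple in $\mathcal P_n$. By \eqref{approx},
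\begin{equation*}
\lim_{m\to\omega}\opn{\alpha_{l,m}(F^m)-Y_j}<2^{-j}\qquad(j\le l).
\end{equation*}
In particular, $\opn{Y_l-Y_j}\le2^{1-j}$ for $j\le l$, so $Y_l$ converges to a tuple $F^\infty$ in $\mathcal P_n$. Choose $m_1<m_2<\cdots$ with $\opn{\alpha_{l,m_l}(F^{m_l})-Y_l}<2^{-l}$, and put $\alpha_l=\alpha_{l,m_l}$. Then $\alpha_l(F^{m_l})\to F^\infty$, which is therefore self-adjoint.
\end{proof}

\begin{corollary}\label{limits}
Let $(F^m)$ be a sequence of self-adjoint $d$-tuples in $\mathcal P_n$ whose joint moments converge. Then the limit is the law of a tuple $F^\infty$ in $\mathcal P_n$, and $W_\infty(F^m,F^\infty)\to0$.
\end{corollary}

\begin{proof}
The second moments converge, so the sequence is bounded. By Theorem \ref{compactness}, every subsequence has a further subsequence converging in $W_\infty$ to a tuple in $\mathcal P_n$. All these tuples have the limiting law, and $W_\infty$ depends only on laws.
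\end{proof}

For general non-commuting tuples, convergence in law does not imply convergence even in $W_2$ \cite{GJNS}. Corollary \ref{limits} shows that every limit theorem within a finite Wigner chaos holds in $W_\infty$. This includes the free Poisson and tetilla limit theorems of \cite{NP13} and \cite{DN}.

\end{document}
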